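\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\GG}{\mathbf G}
\newcommand{\HH}{\mathbf H}
\newcommand{\AU}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\RR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\g}{\mathfrak g}
\newcommand{\OO}{\mathfrak O}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Con}{\mathrm{Con}}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}

\title[Non-uniform lattices and asymptotic cones]{Non-uniform lattices are determined by the topology of one asymptotic cone}
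\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an irreducible non-uniform lattice in a semisimple Lie group whose simple factors have real rank at least $2$, for example $\SL_n(\Z)$, $n\ge3$. We prove that if one asymptotic cone of a finitely generated group is homeomorphic to one asymptotic cone of $\Gamma$, then this group is commensurable with $\Gamma$ modulo a finite normal subgroup. The ultrafilters, the scaling sequences and the homeomorphism are arbitrary. Eskin's quasi-isometric rigidity theorem for these groups is a special case.
\end{abstract}

\maketitle

\section{Introduction}

Asymptotic cones first appeared in Gromov's work on polynomial growth \cite{Gro} and were defined for all finitely generated groups by van den Dries and Wilkie \cite{DW}. Quasi-isometric groups have bi-Lipschitz equivalent cones, so the topology of cones can be used to tell groups apart. How much of a group can be recovered from this topology?

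For many groups very little can. All non-elementary hyperbolic groups have the same cone \cite{DP}, and nilpotent groups of the same Hirsch length have homeomorphic cones \cite{Pa}. Osin and Sapir \cite{OS}, and independently Sisto \cite{Si}, showed that the cones of a relatively hyperbolic group depend only on those of its peripheral subgroups. For instance, cones do not distinguish a hyperbolic knot group from $\Z^2*\Z$. A single cone carries still less information: there are torsion groups and amenable groups which share a cone with the free group \cite{OOS}. The known positive results about a single cone detect a class of groups. A group with a locally compact cone is virtually nilpotent \cite{Sa}, and a finitely presented group with a cone which is a tree is hyperbolic (M.~Kapovich and Kleiner, appendix to \cite{OOS}).

We show that for $\SL_n(\Z)$ and its relatives the topology of one cone determines the group itself.

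\begin{defn}
A group $\Gamma$ is an {\it admissible lattice} if it is an irreducible non-uniform lattice in a connected semisimple Lie group with finite center, all of whose simple factors have real rank at least $2$. Two groups are {\it commensurable} if they have isomorphic subgroups of finite index.
\end{defn}

\begin{thm}\label{main}
Let $\Gamma$ be an admissible lattice and let $\Theta$ be any finitely generated group. Suppose that some asymptotic cone $\Con^{\omega'}(\Theta,d')$ is homeomorphic to some asymptotic cone $\Con^\omega(\Gamma,d)$. Then $\Theta$ has a finite normal subgroup $K$ such that $\Theta/K$ is commensurable with $\Gamma$.
\end{thm}

\begin{cor}
A finitely generated group is quasi-isometric to an admissible lattice $\Gamma$ if and only if one of its asymptotic cones is homeomorphic to an asymptotic cone of $\Gamma$.
\end{cor}

\begin{ex}
The groups $\SL_n(O)$, $n\ge3$, and $\mathrm{Sp}_{2n}(O)$, $n\ge2$, are admissible for the ring of integers $O$ of any number field. Thus a finitely generated group which shares a cone with $\SL_3(\Z)$ is finitely presented and has property (T), and no cone of $\SL_3(\Z[\sqrt2])$ is homeomorphic to a cone of $\SL_3(\Z[\sqrt3])$.
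\end{ex}

For groups quasi-isometric to $\Gamma$, the conclusion of Theorem \ref{main} is due to Eskin \cite{Es}. Dru\c tu \cite{Dr} gave a second proof using asymptotic cones. Grayevsky \cite{Gra} showed that a group which is sublinearly bi-Lipschitz equivalent to $\Gamma$ is, modulo a finite kernel, a lattice in the same Lie group. All these results start with a map between the two groups. In Theorem \ref{main} no such map is given, and producing one is the main difficulty. We do not use quasi-isometric rigidity in the proof.

The theorem fails for uniform lattices, since any two of them in the same Lie group are quasi-isometric, and it fails in rank one by \cite{OS,Si}. We do not know whether it holds for Hilbert modular groups.

The first half of the proof is a description of all homeomorphisms of a cone. We may assume that $\Gamma=\GG(\Z)$, where $\GG$ is an adjoint $\Q$-group. Let $\AU$ be the automorphism group of $\GG$. Let $\Z_1$ be the ring of all $(x_n)\in\Z^\omega$ with $|x_n|\le e^{O(d_n)}$, and let $\RR$ be obtained from $\Z_1$ by inverting the non-zero elements with $|x_n|\le e^{o(d_n)}$. The cone is the orbit of its base point $o$ under $\GG(\Z_1)$, and we shall see that $\AU(\RR)$ acts on it as well.

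\begin{thm}\label{homeo}
The self-homeomorphisms of $\Con^\omega(\Gamma,d)$ are precisely the maps
$$\gamma o\mapsto a\,\sigma(\gamma)o\qquad(\gamma\in\GG(\Z_1)),$$
where $a\in\AU(\RR)$ and $\sigma$ is an automorphism of the ring $\Z_1$.
\end{thm}

This is an analogue of the topological rigidity of Euclidean buildings proved by Kleiner and Leeb \cite{KL}, and we adapt their local argument. Flats which stay close to a lattice orbit, and flats with holes, were used in \cite{EF,Es,Dr}. The use of Tits' theorem to extract a field from a cone follows Kramer, Shelah, Tent and Thomas \cite{KSTT}.

In the second half we regard cones as saturated structures, as in \cite{KSTT} and \cite[Section 7]{OS}. Theorem \ref{homeo} applies to the ultrapowers of a cone as well. By the argument behind the definability theorems of Beth and Svenonius, it follows that the ring $\Z_1$ can be defined from the word metric of $\Theta$. Since balls in $\Theta$ are finite, this ring must consist of ordinary integers at each finite stage, and we obtain matrix representations of large balls in $\Theta$. The Continuum Hypothesis (CH) is used at this step and is then eliminated, so that Theorem \ref{main} holds in ZFC.

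Section 2 contains background material. In Section 3 we study the cone of $\Gamma$ as a subset of a building, and in Section 4 we extend its homeomorphisms to that building. Theorem \ref{homeo} is proved in Section 5, and Theorem \ref{main} in Sections 6 and 7.

\section{Preliminaries}

\noindent{\bf Ultraproducts.} Fix a non-principal ultrafilter $\omega$ on a countable set and a scaling sequence $d=(d_n)$ with $\lim^\omega d_n=\infty$. A subset of an ultraproduct is {\it internal} if it is an ultraproduct of subsets, and a map is internal if its graph is. We use \L o\'s' theorem and two standard facts \cite{CK}. An internal set covered by countably many internal sets is covered by finitely many of them ({\it saturation}). A non-empty internal subset of $\N^\omega$ has a least element ({\it induction}).

For a sequence $x=(x_n)$ of numbers, vectors or matrices, put
$$\ell(x)={\lim}^\omega\,\frac{\log\|x_n\|}{d_n}\in[-\infty,\infty].$$
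We call $x$ {\it moderate} if $\ell(x)<\infty$. Thus $\Z_1$ is the ring of moderate elements of $\Z^\omega$. Let $\Z_0=\{x\in\Z_1\mid \ell(x)\le0\}$, let $\Q_0\subset\Q_1$ be the fields of fractions of these rings, and let $\RR=\Q_0\Z_1$. A non-zero $x\in\RR$ satisfies $\ell(x)\ge0$, with equality if and only if $x\in\Q_0$.

\medskip
\noindent{\bf Arithmetic groups.} By the arithmeticity theorem \cite{Ma}, we may assume that $\Gamma=\GG(\Z)$ and $\GG=\mathrm{Res}_{k/\Q}\HH$. Here $\HH$ is an adjoint, absolutely simple, isotropic group over a number field $k$, of rank at least $2$ over every archimedean completion $k_v$. A rational basis of the Lie algebra $\g$ of $\GG$ identifies $\AU=\mathrm{Aut}(\g)$ with a subgroup of $\mathrm{GL}_N$ whose identity component is $\GG$. We write
$$G=\GG(\R),\qquad \Gamma_1=\GG(\Z_1),\qquad \Lambda=\GG(\RR),$$
and let $\widehat G$ be the group of moderate elements of $G^\omega$. The group $\Gamma$ is Zariski dense and finitely presented, and a non-trivial normal subgroup of a finite index subgroup of $\Gamma$ has finite index \cite{Ma}. Since $\GG$ is $\Q$-simple and isotropic, $\g$ has a rational basis $E_1,\dots,E_N$ of nilpotent elements. We scale it so that the entries of $u_j(x)=\exp(x\,\mathrm{ad}E_j)$ belong to $\Z[x]$.

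In characteristic $0$, a morphism between varieties defined over a field $E$, which takes a Zariski dense set of $E$-points to $E$-points, is defined over $E$. Indeed, it agrees with all its Galois conjugates. We refer to this fact as {\it descent}.

Let $X$ be the symmetric space of $G$. A base point $o\in X$ determines a Euclidean norm on $\g_\R$. We normalize the metric so that for $g\in\AU(\R)$ the number $\dist(o,go)$ is the Euclidean norm of the vector of logarithms of the singular values of $g$. Put
$$\Delta=\Con^\omega(X,d),\qquad Y={\lim}^\omega\,\Gamma o=\Gamma_1o\subset\Delta .$$
The set $Y$ is closed, and $\ell(g)\le\dist(o,go)$ in $\Delta$ for moderate $g$. By Lubotzky, Mozes and Raghunathan \cite{LMR}, the orbit map $\Gamma\to X$ is a quasi-isometric embedding. Hence $Y$, with the metric $\dist$ restricted from $\Delta$, is bi-Lipschitz equivalent to $\Con^\omega(\Gamma,d)$. From now on we work with $Y$.

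\medskip
\noindent{\bf Buildings.} The space $\Delta$ is a complete CAT(0) Euclidean building \cite[Theorem 5.2.1]{KL}. It is the product of irreducible buildings $\Delta_v$, one for each archimedean place of $k$. Let $r$ be its dimension and $W$ its Weyl group. Fix a maximal flat $\exp(\mathfrak a)o$ in $X$, and for $T\in\mathfrak a$ let $[T]\in\Delta$ be the limit of $\exp(d_nT)o$. These points form an apartment $A_0$, in which every hyperplane parallel to the kernel of a root is a wall. The apartments of $\Delta$ are the $\widehat G$-translates of $A_0$. Every oriented segment has a {\it type}, which is a unit vector in a fixed closed Weyl chamber of $\mathfrak a$ and is preserved by $\widehat G$. We need the following facts, for which we refer to \cite[Sections 4--6]{KL}.

\begin{enumerate}
\item[(B$_1$)] Germs of sectors with tip $x$ are the chambers of a spherical building, and any two of them lie in an apartment. The boundary $\partial\Delta$ is a spherical building whose apartments are the boundaries of the apartments of $\Delta$.
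\item[(B$_2$)] The union of the flats parallel to a wall is the product of the wall and an $\R$-tree. Hence a flat half-space $D$ bounded by a wall is a half-apartment. If the boundary of $D$ at infinity lies in that of an apartment $A$, then $D\cap A$ contains a half-apartment.
\item[(B$_3$)] Let $E\ne0$ be a root vector for a root $\alpha$, and let $t\in\R^\omega$ be bounded. Then $\exp(tE)$ fixes $D=\{[T]\mid\alpha(T)\ge0\}$ pointwise. If $\ell(t)=0$, then $\exp(tE)A_0\cap A_0=D$.
\item[(B$_4$)] If $M\subset\Delta$ is homeomorphic to $\R^r$ and $x\in M$, then near $x$ the set $M$ coincides with a finite union of sectors with tip $x$ \cite[Section 6.2]{KL}; see also \cite[Section 6]{Kr}.
\end{enumerate}

The moderate elements of $\R^\omega$ form a henselian valuation ring with maximal ideal $\{\ell=-\infty\}$. Its residue field $F$ is real closed and contains $\R$ and $\Q_1$. The action of $\widehat G$ on $\Delta$ factors through its quotient $\GG(F)=\prod_v\HH(F_v)$, where $F_v=F\otimes_\R k_v$. The entries of $\exp(-td_nT)g_n\exp(td_nT)$ show that the stabilizer of the endpoint of the ray $[tT]$, $t\ge0$, is the group of $F$-points of the parabolic subgroup defined by $T$. Thus $\partial\Delta_v$ is the Tits building of $\HH$ over $F_v$ (cf.\ \cite[Section 2]{KSTT}).

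\section{The cone of a lattice as a subset of a building}

Let $\mathbf S$ be a maximal $\Q$-split torus in a minimal $\Q$-parabolic subgroup $\PP$ of $\GG$. Let $\mathfrak s^+$ be the closed positive chamber in the Lie algebra $\mathfrak s$ of $\mathbf S(\R)$. We choose $o$ and $\mathfrak a$ so that $\mathfrak s^+$ lies in the fixed Weyl chamber of $\mathfrak a$. For $x=go\in\Delta$ and $v\in(\bigwedge^j\g_\R)^\omega$, put $\ell(v,x)=\ell(g^{-1}v)$. This does not depend on the choice of $g$. If $v\ne0$ has coordinates in $\RR$, then $\ell(v,\cdot)\ge0$ on $Y$.

\begin{lem}\label{red}
The following hold.
\begin{enumerate}
\item[(a)] Every point of $\Delta$ has the form $\lambda[T]$ with $\lambda\in\Lambda$, $T\in\mathfrak s^+$.
\item[(b)] A point $x$ lies in $Y$ if and only if $\ell(v,x)\ge0$ for all non-zero $v\in\Z_1^N$. In particular, $\AU(\RR)$ preserves $Y$.
\item[(c)] We have $\dist(\lambda[T],Y)=|T|$. If $T\neq0$, every shortest segment from $Y$ to $\lambda[T]$ has type $T/|T|$.
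\end{enumerate}
\end{lem}

\begin{proof}
By reduction theory \cite[Theorem 13.1]{Bo}, every $x_n\in X$ is at uniformly bounded distance from a point $\gamma_nq\exp(T_n)o$, where $\gamma_n\in\Gamma$, $T_n\in\mathfrak s^+$, and $q$ belongs to a fixed finite subset of $\GG(\Q)$. Let $v$ be a rational root vector for a simple $\Q$-root $\alpha$. The vector $\gamma_nqv$ has bounded denominator, and its norm at $x_n$ is comparable to $e^{-\alpha(T_n)}$. Hence $\alpha(T_n)\le\dist(o,x_n)+O(1)$. So if $(x_n)$ represents $x\in\Delta$, then $\gamma=(\gamma_n)$ is moderate and $x=\gamma q[T]$. If $T=0$, then $x\in Y$. Otherwise $\ell(\gamma qv,x)=-\alpha(T)<0$ for some $\alpha$. This proves (a) and (b).

For a proper $\Q$-parabolic $\mathbf Q\supseteq\PP$, let $w_{\mathbf Q}$ be an integral vector spanning the top exterior power of the Lie algebra of its unipotent radical, and let $\chi_{\mathbf Q}$ be its weight. In the horospherical coordinates $g=nm\exp(T')$ associated with $\PP$, where $T'\in\mathfrak s$, we have $\log\|g^{-1}w_{\mathbf Q}\|=-\chi_{\mathbf Q}(T')+\mathrm{const}$. For a unit vector $T\in\mathfrak s^+$, the Busemann function of the ray $\exp(tT)o$ takes the value $-\langle T,T'\rangle$ at $go$. The weights $\chi_{\mathbf Q}$ of the maximal $\mathbf Q$ are positive multiples of the fundamental weights. Therefore the rescaled limit $b_T$ of this Busemann function is a non-negative combination of the functions $\ell(w_{\mathbf Q},\cdot)$, and $b_T\ge0$ on $Y$.

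The function $b_T$ is convex and $1$-Lipschitz, $b_T([tT])=-t$, and $b_T$ decreases with unit speed along all rays asymptotic to the ray $[tT]$. Hence $\dist([tT],Y)=t$. Moreover, $b_T$ decreases with unit speed along a shortest segment from $Y$ to $[tT]$ followed by the rest of the ray. This path is therefore a geodesic, and its type is $T$.
\end{proof}

\begin{prop}\label{stab}
The stabilizer of $Y$ in $\GG(F)$ is $\Lambda$.
\end{prop}

\begin{proof}
Let $w=w_\PP$, $\chi=\chi_\PP$, and let $T_0$ be the unit vector dual to $\chi$. It lies in the interior of $\mathfrak s^+$, and $\ell(w,\cdot)=|\chi|\,b_{T_0}$. In the exterior power containing $w$, the weight $\chi$ has multiplicity one, and $\chi'(T_0)<\chi(T_0)$ for all other weights $\chi'$. The weight spaces are rational. Hence for a vector $v$ with coordinates in $\RR$,
\begin{equation}\label{gap}
\ell(v,[T_0])=-\chi(T_0)\quad\Longrightarrow\quad v=sw\ \text{ with }\ \ell(s)=0 .
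\end{equation}

Suppose that $g\in\GG(F)$ preserves $Y$. Multiplying by an element of $\Lambda$, we may assume that $go=o$. Fix $q\in\GG(\Q)$ and consider the ray $\mathfrak r(t)=gq[tT_0]$. It starts at $o$, has type $T_0$, and $\dist(\mathfrak r(t),Y)=t$. By Lemma \ref{red}, $\mathfrak r(t)=\lambda_t[tT_0]$ for some $\lambda_t\in\Lambda$. The function $h_t=\ell(\lambda_tw,\cdot)/|\chi|$ is $1$-Lipschitz, is non-negative at $o$, and equals $-t$ at $\mathfrak r(t)$. So $h_t(\mathfrak r(s))=-s$ for $0\le s\le t$. Applying (\ref{gap}) to $\lambda_1^{-1}\lambda_tw$, we get $h_t=h_1$ for $t\ge1$. Thus $h_1$ decreases with unit speed along all of $\mathfrak r$.

A convex $1$-Lipschitz function on a CAT(0) space has at most one such ray from a given point. Hence $\mathfrak r$ is asymptotic to the ray $\lambda_1[tT_0]$, that is, $gq\PP(F)=\lambda_1\PP(F)$. Since $h_1(o)=0$, the coordinates of $\lambda_1w$ lie in $\Q_0$. So $g$ takes a Zariski dense set of rational points of $\GG/\PP$, viewed as the orbit of the line through $w$, to $\Q_0$-points. The action of $\GG$ on $\GG/\PP$ is faithful, and descent gives $g\in\GG(\Q_0)\subset\Lambda$.
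\end{proof}

We next show that $Y$ contains many flats.

\begin{defn}[{\bf Generic parameters}]
Let $B$ be the unit ball in $\R^m$. A subset of $B^\omega$ is {\it thin} if it is covered by countably many internal sets $\prod^\omega B_n$ with $\ell(\mathrm{vol}\,B_n)<0$. A property holds for {\it generic} $t\in B^\omega$ if it holds outside a thin set.
\end{defn}

By saturation, an internal set with $\ell(\mathrm{vol}\,B_n)=0$ is not thin. We use the non-divergence theorem of Kleinbock and Margulis \cite[Theorem 5.2]{KM}; see \cite[Section 3]{BKM} for polynomials in several variables. Let $h\colon\R^m\to\SL_N(\R)$ be a polynomial map and let $0<\rho\le1/N$. Suppose that $\sup_B\|h(t)v\|\ge\rho$ for all non-zero $v\in\bigwedge^j\Z^N$ and all $j$. Then the set of $t\in B$ for which $h(t)\Z^N$ has a non-zero vector shorter than $\e$ has volume at most $C(\e/\rho)^\kappa$, where $C,\kappa>0$ depend only on $m$, $N$ and the degree of $h$. Together with Lemma \ref{red}(b) this gives the following.

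\begin{enumerate}
\item[($*$)] Let $g_n\colon\R^m\to G$ be polynomial maps of bounded degree with moderate coefficients. If $\sup_B\|g_n(t)^{-1}v\|\ge c>0$ for $\omega$-almost all $n$ and all non-zero $v\in\bigwedge^j\Z^N$, $1\le j\le N$, then $g(t)o\in Y$ for generic $t$.
\end{enumerate}

\begin{lem}\label{gen1}
Let $\psi\colon\R^m\to G$ be a polynomial map with $\psi(0)=1$, let $a\in\widehat G$, and let $Z\subset Y$ be separable. Then $a\psi(t)a^{-1}Z\subset Y$ for generic $t$.
\end{lem}

\begin{proof}
For a point $\gamma o\in Z$ with $\gamma\in\Gamma_1$, apply ($*$) to $a\psi(t)a^{-1}\gamma$; the hypothesis holds because of the value at $t=0$. It suffices to do this for a countable dense subset of $Z$, since $Y$ is closed.
\end{proof}

Now let $\psi(t)=u_1(\e t_1)\cdots u_N(\e t_N)$, where the real number $\e>0$ is so small that $\psi$ is a diffeomorphism from a neighborhood of $\overline B$ onto a neighborhood of $1$ in $G$.

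\begin{lem}\label{gen2}
There is a constant $C$ with the following property. Let $a\in\widehat G$, let $s\ge0$, and let $Z\subset\Delta$ be separable. Then for generic $t$, the element $g=(\psi(e^{-sd_n}t_n))$ satisfies $agz\in Y$ for all $z\in Z$ with $\dist(z,o)>C(s+\ell(a))$.
\end{lem}

\begin{proof}
Below $c$ and $D$ denote various positive constants which depend only on $\GG$ and $\psi$. Let $\mathcal E$ be the complex span of $G$ in the endomorphisms of $\bigwedge^j\g_{\mathbb C}$. For $b\in G$ put
$$\|b,v\|=\sup\{\|bEv\|\mid E\in\mathcal E,\ \|E\|\le1\}.$$
We claim that $\|b,v\|\ge c\|b\|^c$ for every integral vector $v$ not fixed by $G$.

Let $v_\mu\ne0$ be the component of $v$ in a non-trivial isotypic summand $\mu$, and let $\|b\|_\mu\ge1$ be the norm of $b$ on this summand. By Burnside's theorem, $\|b,v\|\ge c\|b\|_\mu\|v_\mu\|$. The isotypic projections are defined over a fixed Galois number field. Multiply these inequalities over all Galois conjugates $\tau\mu$. The vectors $v_{\tau\mu}$ are the conjugates of a non-zero algebraic vector with bounded denominator, so $\prod_\tau\|v_{\tau\mu}\|\ge c$. The sum of the summands $\tau\mu$ is a non-trivial rational representation of $\GG$, hence a faithful one, so $\prod_\tau\|b\|_{\tau\mu}\ge c\|b\|^c$. This proves the claim.

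The set $\psi(B)^{-1}$ spans $\mathcal E$. For a polynomial of bounded degree and $0<\theta\le1$, the supremum on $\theta B$ is at least $c\theta^D$ times the supremum on $B$. So for all $a,b\in G$,
$$\sup_{t\in B}\|b\,\psi(\theta t)^{-1}a^{-1}v\|\ge c\theta^D\|b,a^{-1}v\|\ge c\theta^D\|a\|^{-D}\|b\|^c .$$
Take $\theta=e^{-sd_n}$ and write $z=b^{-1}o$ with $b\in\widehat G$. If $\dist(z,o)>C(s+\ell(a))$ with $C$ large, the right side exceeds $1$ $\omega$-almost surely. For non-zero integral $v$ fixed by $G$, the left side equals $\|v\|\ge c$. It remains to apply ($*$) to a countable dense set of such points $z$.
\end{proof}

Let $\cA$ be the set of all apartments $A$ such that $A\setminus Y$ is bounded.

\begin{cor}\label{many}
Every point of $Y$ lies in an apartment contained in $Y$. Every two points of $\Delta$ lie in a member of $\cA$.
\end{cor}

\begin{proof}
Lemma \ref{gen2} with $a=1$, $s=0$, $Z=A_0$ gives an apartment in $Y$, and $\Gamma_1$ is transitive on $Y$. Let $x,y\in aA_0$. If $s$ is large, the element $g$ of Lemma \ref{gen2} fixes $a^{-1}x$ and $a^{-1}y$, because $\ell(g-1)\le-s$. Then $x,y\in agA_0\in\cA$.
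\end{proof}

\section{Extending homeomorphisms to the building}

In this section we fix a homeomorphism $\phi\colon Y\to Y$ and establish the following.

\begin{thm}\label{ext}
The map $\phi$ extends to a bijection $\Phi$ of $\Delta=\prod\Delta_v$ which is a product of homotheties $\Delta_v\to\Delta_{v'}$ for some permutation $v\mapsto v'$.
\end{thm}

We need four lemmas.

\begin{lem}\label{comb}
Let $\mathcal C$ be a non-empty set of at most $|W|$ chambers in a spherical building of type $W$. If every panel of every member of $\mathcal C$ lies in another member, then $\mathcal C$ is an apartment.
\end{lem}

\begin{proof}
Fix $c\in\mathcal C$. Every reduced word is the type of a gallery in $\mathcal C$ starting at $c$. So $\mathcal C$ has exactly one chamber at each Weyl distance from $c$. Extending reduced words, we see that every member lies on a minimal gallery from $c$ to the unique member opposite to $c$.
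\end{proof}

A {\it similarity} between apartments is a bijection which takes walls to walls and becomes an isometry after rescaling the irreducible factors of its domain.

\begin{lem}\label{local}
Let $V\subset Y$ be an open subset of an apartment $A$. Near every point of $V$, the map $\phi|_V$ agrees with a similarity from $A$ onto an apartment.
\end{lem}

\begin{proof}
Let $M\subset Y$ be homeomorphic to $\R^r$ and let $y\in M$. By (B$_4$), the germ of $M$ at $y$ is a union of distinct germs of sectors $c_1,\dots,c_m$, which we call its chambers. We first show that $\phi$ takes the chambers of $M$ to those of $\phi(M)$.

Fix $i\ne j$. Choose an apartment containing $c_i$ and $c_j$, and in it a half-apartment $D$, with $y$ on its wall, which contains $c_i$ but not $c_j$. Let $u(t)$ be the conjugate of the group in (B$_3$) corresponding to this apartment and $D$. If $u(t)c_l=u(t')c_l=c_j$, then $u(t-t')$ fixes $c_j$, so $\ell(t-t')<0$. Thus for generic $t$ the set $M_{ij}=u(t)M$ has $c_i$, but not $c_j$, as a chamber. By Lemma \ref{gen1} we can also arrange that $M_{ij}\subset Y$.

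On the level of germs, $c_i$ is the closure of the interior in $M$ of $M\cap\bigcap_{j\ne i}M_{ij}$. By (B$_1$) and (B$_4$), the germ of $\phi(M)\cap\bigcap_{j\ne i}\phi(M_{ij})$ is a union of faces of chambers of $\phi(M)$. Hence $\phi(c_i)$ is a non-empty union of chambers of $\phi(M)$, and different $i$ give different chambers. The same argument applies to $\phi^{-1}$. So $\phi(M)$ has exactly $m$ chambers, namely the $\phi(c_i)$.

Let $M$ be a ball in $V$ about $y$. Then $m=|W|$. Since $\phi(M)$ is a manifold without boundary, its chambers satisfy the hypothesis of Lemma \ref{comb}. Thus $\phi$ maps a neighborhood of $y$ in $A$ onto an open subset of an apartment $A'$. At every point of this neighborhood it induces an isomorphism of Coxeter complexes, and so takes germs of walls to germs of walls. The isomorphism at $y$ is induced by an isometry. Use this isometry to identify $A'$ with $A$, and take $y$ as the origin.

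A connected piece of a wall near $y$ is mapped into one wall. There are finitely many directions of walls, so by continuity this wall is parallel to the original one. Hence near $y$ we have $\alpha(\phi(z))=f_\alpha(\alpha(z))$ for every root $\alpha$, where $f_\alpha$ is continuous and preserves signs. If $\alpha,\beta$ are adjacent simple roots, then $\alpha+\beta$ is a root, and $f_{\alpha+\beta}(s+s')=f_\alpha(s)+f_\beta(s')$ for all small $s,s'$. So $f_\alpha$ and $f_\beta$ are linear near $0$ with the same positive slope. This proves the lemma, because every component of the Dynkin diagram has at least two vertices.
\end{proof}

\begin{lem}\label{hole}
For every $A\in\cA$ there is a similarity $\Phi_A$ from $A$ onto a member of $\cA$ which agrees with $\phi$ outside a bounded set. If $A\subset Y$, then $\Phi_A=\phi|_A$.
\end{lem}

\begin{proof}
Let $V\subset Y$ be the complement of a large closed ball in $A$. It is connected. By Lemma \ref{local} we can rescale the factors of $A$ so that $\phi|_V$ is a local isometric embedding. Local geodesics in $\Delta$ are geodesics. So, by (B$_2$), $\phi$ maps every half-apartment $D\subset V$ isometrically onto a half-apartment, taking sectors to sectors. This assigns a chamber of $\partial\Delta$ to every chamber of $\partial A$. Two adjacent chambers of $\partial A$ lie at infinity of some such $D$. Hence Lemma \ref{comb} shows that the image chambers form the boundary of an apartment $A'$.

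By (B$_2$), each $D\subset V$ contains a half-apartment which is mapped into $A'$. Taking one $D$ for each root, we see that $\phi$ maps the complement of a larger ball into $A'$. There it is a local isometry on a connected set, so it agrees with an isometry $\Phi_A\colon A\to A'$. In particular $A'\in\cA$. If $A\subset Y$, then $\phi|_A$ is itself isometric. It equals $\Phi_A$ by uniqueness of geodesics.
\end{proof}

A {\it chain at $x$} is a finite sequence of apartments in which any two consecutive members share a half-apartment containing $x$.

\begin{lem}\label{chain}
If $A,A'\in\cA$ and $x\in A\cap A'$, then $A$ and $A'$ are joined by a chain at $x$ consisting of members of $\cA$.
\end{lem}

\begin{proof}
Let $U=\psi(B)$, with $\psi$ as in Lemma \ref{gen2}. Choose root vectors $E_1',\dots,E_p'$ forming a basis of the sum of the root spaces of $\mathfrak a$. Taking $U$ small and using coordinates of the second kind, we write every $g\in U$ as
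$$g=\exp(t_1E_1')\cdots\exp(t_pE_p')z,$$
where $|t|<1$ and $z$ centralizes $\mathfrak a$. For $g\in U^\omega$, the partial products applied to $A_0$ give a chain at $o$ from $A_0$ to $gA_0$, by (B$_3$). We call it the standard chain of $g$.

The elements $b\in\widehat G$ fixing $o$, for which $A_0$ and $bA_0$ are joined by a chain at $o$, form a group. This group contains $U^\omega$ and all elements preserving $A_0$ and $o$. The stabilizer of $o\in X$ in $G$ is compact, so for some $m$ each of its elements is a product of $m$ elements of $U$ and an element which fixes $o$ and normalizes $\mathfrak a$. By the Cartan decomposition, our group is the whole stabilizer of $o$ in $\widehat G$.

Write $A=aA_0$ and $A'=a'A_0$ with $ao=a'o=x$. Put $b=a^{-1}a'$ and fix a chain at $o$ from $A_0$ to $bA_0$. For generic $g\in U^\omega$, the element $ag$ takes this chain into $\cA$, by Lemma \ref{gen2}. For generic $g$, the element $a$ takes the standard chain of $g$ into $\cA$, by Lemma \ref{gen1} applied to $A\cap Y$. Likewise, for generic $g'\in U^\omega$, the element $a'$ takes the standard chain of $g'$ into $\cA$.

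Since $\ell(b)=0$, the sets $U\cap b_nUb_n^{-1}$ have Haar measure $e^{-o(d_n)}$. Conjugation preserves Haar measure, so all three conditions can be met with $g'=b^{-1}gb$. Then $a'g'=agb$, and the three chains together join $A$ to $A'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ext}]
Suppose that $A,A'\in\cA$ share a half-apartment $D$. The maps $\Phi_A$ and $\Phi_{A'}$ agree on $D$ outside a bounded set. They are affine, and every point of $D$ lies on a line contained in $D$, so they agree on $D$. In particular they permute and rescale the factors in the same way. By Lemma \ref{chain} and Corollary \ref{many}, the maps $\Phi_A$ fit together to a map $\Phi\colon\Delta\to\Delta$ extending $\phi$, and they all have the same permutation and the same ratios. Since any two points lie in a member of $\cA$, the map $\Phi$ is a product of homothetic embeddings of the factors. The same construction applied to $\phi^{-1}$ gives its inverse.
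\end{proof}

\section{Homeomorphisms of asymptotic cones of lattices}

Let $O$ be the ring of integers of $k$. Put $L=k\otimes\Q_1\subset k^\omega$ and $\OO=L\cap O^\omega=O\otimes\Z_1$. Thus $L$ is the field of elements of moderate height. The next lemma adapts J.~Robinson's definition of $\Z$ in a number field \cite{Ro}, with quaternion algebras used as in Poonen's paper \cite{Po}. We have to check that only moderate elements are needed.

\begin{lem}\label{rob}
Every automorphism $\tau$ of the field $L$ preserves $\Z_1$.
\end{lem}

\begin{proof}
{\it Step 1: $\tau(\OO)=\OO$.} Let $\mathfrak p$ be a prime of $O$ over a rational prime $p$. Choose $a$ and $b=1+4c_0$, with $a,c_0\in O$, so that $a,b$ are positive at all real places, $v_{\mathfrak p}(a)=1$, and $X^2-X-c_0$ is irreducible modulo $\mathfrak p$. The quaternion algebra $(a,b)$ ramifies at a set $\Sigma\ni\mathfrak p$ of finite places dividing $2ab$. Choose $c,\varpi\in O$ so that for every $\mathfrak q\in\Sigma$ we have $v_{\mathfrak q}(\varpi)=1$ and $X^2-X-c$ is irreducible modulo $\mathfrak q$. Apart from positivity these are congruence conditions, so $a,b,c,\varpi$ can be taken of size polynomial in $p$.

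For $z\in k$, let $s(z)$ be the discriminant of $X^2-(1+\varpi z^2)X-c$, and let $Q_z$ be the quadratic form $\langle a,b,-ab,-s(z)\rangle$. Let $\mathfrak q\in\Sigma$. If $v_{\mathfrak q}(z)\ge0$, this polynomial is irreducible modulo $\mathfrak q$, so $s(z)$ is not a square in $k_{\mathfrak q}$. If $v_{\mathfrak q}(z)<0$, its Newton polygon has two slopes, so $s(z)$ is a non-zero square. In a local quaternion division algebra, the squares of the non-zero pure quaternions are exactly the non-squares of the center. At the places outside $\Sigma$ the form $\langle a,b,-ab\rangle$ is isotropic. By the Hasse--Minkowski theorem,
\begin{equation}\label{hm}
Q_z\text{ is isotropic over }k\quad\Longleftrightarrow\quad v_{\mathfrak q}(z)\ge0\text{ for all }\mathfrak q\in\Sigma .
\end{equation}
An isotropic quaternary form over $k$ has a non-trivial zero whose height is bounded by a polynomial in the height of the form \cite{Ra}. Hence a quaternary form over $L$ is isotropic over $L$ if and only if it is isotropic over $k^\omega$.

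Suppose that $0\le x\in\Z_1$ and $\tau(x)\notin\OO$. Then $v_{\mathfrak p}(\tau(x))<0$ for some sequence of primes $\mathfrak p$ lying over a moderate $p$. The corresponding $a,b,c,\varpi$ belong to $\OO$. Let $Q'_z$ be the form obtained from $Q_z$ by applying $\tau^{-1}$ to these four parameters. The set of $m\in[0,x]\subset\Z_1$ for which $Q'_m$ is isotropic over $k^\omega$ is internal. By (\ref{hm}), it consists of those $m$ for which $\tau(m)$ is integral at $\Sigma$. So it contains $0$, is closed under adding $1$ within $[0,x]$, and does not contain $x$. This contradicts induction. Thus $\tau(\Z_1)\subset\OO$. Also $\tau(O)=O$, because $k$ is the algebraic closure of $\Q$ in $L$. Applying the same argument to $\tau^{-1}$, we get $\tau(\OO)=\OO$.

{\it Step 2.} Let $J$ be the set of $m\ge0$ in $\Z_1$ such that $\tau([0,m])\subset\Z_1$. We show that $\tau(J)$ contains every $l\in\N^\omega$ with $2^{l^4}\in\Z_1$. We may assume that $l\notin\N$.

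Let $D=[k:\Q]$, $f(X)=\prod_{j=0}^l(X-j)$ and $b_1=(l+D)!$. Suppose that $z\in O^\omega$ and $(z+1)\cdots(z+D)$ divides $b_1$. Then the monic polynomial $\mathrm{Norm}(X+z)$ is at most $b_1^D$ in absolute value at $X=1,\dots,D$. So all conjugates of $z$ are at most $b_2=Cb_1^D$ in absolute value, for an integer $C$ depending only on $D$. Put $b_3=(2b_2)^{l+2}$ and $b_4=f(b_3)$. If also $z-b_3$ divides $b_4$, then it divides $f(z)$, whose norm is smaller in absolute value, and so $f(z)=0$. Therefore the conditions
\begin{equation}\label{code}
(z+1)\cdots(z+D)\mid b_1,\qquad (z-b_3)\mid b_4
\end{equation}
define the subset $[0,l]$ of $O^\omega$. We have $\log b_i=O(l^3\log l)$, so $b_i\in\Z_1$.

Let $I\subset O^\omega$ be the internal set defined by (\ref{code}) with $\tau^{-1}(b_i)$ in place of $b_i$. Divisibility in $\OO$ agrees with divisibility in $O^\omega$, so $I\cap\OO=\tau^{-1}([0,l])$. The non-negative integers in $I$ are bounded by $|\mathrm{Norm}(\tau^{-1}b_1)|\in\Z_1$. Let $m\ge0$ be the least integer with $m+1\notin I$. Then $m\in J$ and $\tau(m)=l$.

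{\it Step 3.} Division with remainder shows that $J$ is closed under sums and products. Let $l=(\lfloor d_n^{1/4}\rfloor)$. By Step 2 and expansion in base $l$, every $q$ with $0<q\le l^5$ equals $\tau(m)$ for some $m\in J$. Let $x\in\Z_1$. Dividing $x$ by $m$ with remainder, we get $\tau(x)\in\Z_1+q\OO$. Write $\tau(x)$ in an integral basis of $O$ whose first element is $1$. All coordinates except the first are divisible by $\mathrm{lcm}(1,\dots,l^5)\ge2^{l^5-1}$. This number is not moderate, so these coordinates vanish. Thus $\tau(\Z_1)\subset\Z_1$, and the same holds for $\tau^{-1}$.
\end{proof}

Fix a positive $\eta\in\Z_1$ with $\ell(\eta)=1$. An automorphism $\sigma$ of $\Z_1$ preserves the order, by the four squares theorem. The value $\ell(x)$ is determined by comparing powers of $|x|$ with powers of $\eta$. So $\sigma$ multiplies $\ell$ by the positive constant $\ell(\sigma\eta)$, and it preserves $\Q_0$ and $\RR$. For $\gamma\in\Gamma_1$, the numbers $\ell(\bigwedge^j\gamma)$ determine the rescaled logarithms of the singular values of $\gamma$. Hence
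$$\sigma_*\colon Y\to Y,\qquad \sigma_*(\gamma o)=\sigma(\gamma)o,$$
is a well-defined homothety with ratio $\ell(\sigma\eta)$. The same formula holds for $\gamma\in\AU(\RR)$, because the stabilizer of $o$ in $\AU(\RR)$ is $\AU(\Q_0)$.

\begin{proof}[Proof of Theorem \ref{homeo}]
We have seen that the maps $a\sigma_*$ are homeomorphisms. Conversely, let $\phi$ be a homeomorphism of $Y$. We may assume that $\phi(o)=o$. Its extension $\Phi$ induces isomorphisms $\partial\Delta_v\to\partial\Delta_{v'}$.

By Tits' theorem \cite[Theorem 5.8]{Ti}, an isomorphism between the buildings of adjoint absolutely simple groups of relative rank at least $2$, over fields of characteristic $0$, is induced by an isomorphism of fields followed by an isomorphism of algebraic groups. An isometry of $\Delta_v$ which is trivial at infinity preserves all apartments, hence all half-apartments, and so is the identity. Therefore conjugation by $\Phi$ maps $\HH(F_v)$ to $\HH(F_{v'})$ by a map $\beta\circ\tau$, where $\tau\colon F_v\to F_{v'}$ and $\beta\colon{}^\tau\HH\to\HH$ are isomorphisms. By Proposition \ref{stab}, $\Phi$ normalizes $\Lambda=\HH(k\otimes\RR)$. We now fix one place $v$.

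The traces of the elements of $\Lambda$ on the Lie algebra $\mathfrak h$ of $\HH$ generate the field $L$. Indeed, take a non-trivial $k$-homomorphism $\SL_2\to\HH$. The trace of the image of $\left(\begin{smallmatrix}1+x&x\\1&1\end{smallmatrix}\right)$ is a non-constant polynomial in $x$ with rational coefficients, and its finite differences recover any $x\in k\otimes\RR$. So $\tau$ restricts to an automorphism of $L$, and $\beta$ is defined over $L$ by descent. By Lemma \ref{rob}, $\tau$ restricts to an automorphism $\sigma$ of $\Z_1$.

The pair $(\beta,\tau)$ gives a $\sigma$-semilinear automorphism of the Lie algebra $\mathfrak h\otimes_kL=\g\otimes_\Q\Q_1$. Hence there is $a\in\AU(\Q_1)$ such that $\phi\lambda\phi^{-1}=a\sigma(\lambda)a^{-1}$ for all $\lambda\in\Lambda$. Both conjugation by $\phi$ and $\sigma$ preserve the stabilizer $\GG(\Q_0)$ of $o$ in $\Lambda$. So $a$ normalizes $\GG(\Q_0)$, and $a\in\AU(\Q_0)$ by descent. In particular $ao=o$, and $\phi(\lambda o)=\phi\lambda\phi^{-1}o=a\sigma(\lambda)o$.
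\end{proof}

We shall need to recognize a homeomorphism from its values at a few points.

\begin{lem}\label{disc}
The following hold.
\begin{enumerate}
\item[(a)] Let $a\in\AU(\Q^\omega)$ be moderate, and suppose that its entries have a common denominator $q$ with $\ell(q)<1/2$. If $a$ moves each of the points $o,u_1(\eta)o,\dots,u_N(\eta)o$ by less than $1/2$, then $a=1$.
\item[(b)] A homeomorphism of $Y$ which fixes every point of the countable set $P=\GG(\Z[\eta])o$ has the form $\sigma_*$ with $\sigma(\eta)=\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The entries of $q\,u_j(x)^{-1}au_j(x)$ are polynomials in $x$ over $\Z^\omega$. Their coefficients, and also their values at $x=\eta$, satisfy $\ell<1$. Considering the leading term, we see that these polynomials are constant. So $a$ commutes with every $u_j$, fixes every $E_j$, and is trivial.

(b) Let $\phi=a\sigma_*$ fix $P$, and let $\gamma\in\GG(\Z[\eta])$. Then $\gamma^{-1}\phi\gamma\phi^{-1}=\gamma^{-1}a\sigma(\gamma)a^{-1}\in\AU(\RR)$ fixes $P$, so it is trivial by (a). Taking $\gamma\in\Gamma$ gives $a=1$. Taking $\gamma=u_1(\eta)$ then gives $\sigma(\eta)=\eta$.
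\end{proof}

\section{Internal maps and the Continuum Hypothesis}

Let $\Theta$ be as in Theorem \ref{main}, with a finite symmetric generating set $S$. We identify $\Con^{\omega'}(\Theta,d')$ with $Y$ by a homeomorphism taking the base point to $o$, and denote the resulting geodesic metric on $Y$ by $\delta$. The group
$$\Pi=\{(g_n)\in\Theta^{\omega'}\mid |g_n|=O(d_n')\}$$
acts transitively on $Y$ by $\delta$-isometries. Put $\pi(g)=g\cdot o$. By saturation, every internal subset of $\Pi$ lies in a ball $\{|g_n|\le Cd_n'\}$.

\begin{lem}\label{unif}
The group $\Pi$ preserves the metric $\dist$ on $Y$. The metrics $\delta$ and $\dist$ are uniformly equivalent and have the same bounded sets.
\end{lem}

\begin{proof}
By Theorem \ref{homeo}, every $g\in\Pi$ is a homothety of the complete space $(Y,\dist)$. If its ratio were not $1$, all orbits of $g$ or of $g^{-1}$ would converge to a fixed point. This is impossible for a $\delta$-isometry. Thus the two metrics define the same topology and are invariant under one transitive group, so they are uniformly equivalent. Each is bi-Lipschitz equivalent to a geodesic metric, so they have the same bounded sets.
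\end{proof}

\begin{defn}[{\bf Nearly internal equations}]
Let $x(a),x'(a)$ be points of $\Delta$ depending on a parameter $a$, which ranges over a subset of an ultraproduct. The equation $x(a)=x'(a)$ is {\it nearly internal} if for every internal set $I$ of parameters and every $\e>0$, some internal subset of $I$ contains all solutions in $I$ and consists of parameters with $\dist(x(a),x'(a))<\e$.
\end{defn}

The next theorem says that the homeomorphism can be chosen so that it comes from relations between finite balls of $\Theta$ and $\Gamma$.

\begin{thm}[Assuming CH]\label{int}
The pair $(\omega,d)$ and the homeomorphism can be changed so that $\omega=\omega'$, $d_n=O(d_n')$, and the equation $\pi(g)=\gamma o$, where $g\in\Pi$ and $\gamma\in\Gamma_1$, is nearly internal.
\end{thm}

For $m\in\Z_1$ put $c(m)=u_1(m\eta)o\in Y$. Then $\dist(c(m),c(m'))\ge1$ for $m\ne m'$, and a set of points $c(m)$ is bounded if and only if $\ell(m)$ is bounded above on it. We equip the powers of $Y$ with the maximum of the metrics $\dist$. Call a subset of $Y^{p+q}$ {\it arithmetic} if it consists of all tuples
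$$(c(m_1),\dots,c(m_p),\gamma_1o,\dots,\gamma_qo),\qquad m_i\in\Z_1,\ \gamma_j\in\Gamma_1,$$
in which the $m_i$ and the entries of the $\gamma_j$ satisfy a given finite system of polynomial equations and inequalities over $\Z$. If $\sigma(\eta)=\eta$, then $\sigma_*$ is an isometry preserving every arithmetic set.

\begin{lem}[Assuming CH]\label{sep}
Let $D\subset Y^s$ be arithmetic, let $I\subset\Pi^s$ be internal, and let $0\le\e<\e'$. Then the sets
$$I_-=\{x\in I\mid\dist(\pi x,D)\le\e\},\qquad I_+=\{x\in I\mid\dist(\pi x,D)\ge\e'\}$$
are separated by an internal set.
\end{lem}

\begin{proof}
As in \cite{KSTT,OS}, regard $\Theta^{\omega'}$ as a first order structure $\mathfrak M$ with a constant for $1$ and the relations $|x_n^{-1}y_n|\le qd_n'$, where $q$ is a positive rational. Add constants for one $\pi$-preimage of each point of the set $P$ from Lemma \ref{disc}. The language is countable, and definable sets are internal. Enumerate the formulas in $s$ variables. Suppose that no definable set separates $I_-$ from $I_+$. Then for every $i$ there are $x^i\in I_-$ and $y^i\in I_+$ which agree on the first $i$ formulas.

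Let $\mathcal U$ be a non-principal ultrafilter on $\N$. The tuples $x=(x^i)$ and $y=(y^i)$ have the same type in $\mathfrak M^{\mathcal U}$. This structure is $\aleph_1$-saturated and, by CH, has cardinality $\aleph_1$. So it has an automorphism taking $x$ to $y$ \cite{CK}. The automorphism induces an isometry $\phi$ of the ultralimit $\lim^{\mathcal U}(Y,\delta,o)$ which fixes $P$. By Lemma \ref{unif}, this ultralimit is the same topological space as $Y^*=\lim^{\mathcal U}(Y,\dist,o)$.

Now $Y^*$ is the space $Y$ associated with the ultrafilter $\mathcal U\otimes\omega$ and the scaling sequence $(i,n)\mapsto d_n$. Its ring of moderate integers consists of the sequences in $\Z_1$ on which $\ell$ is bounded above, modulo $\mathcal U$. So the ultralimit $D^*$ of $D$ is the arithmetic set given by the same system and the same $\eta$. By Lemma \ref{disc}(b) applied to $Y^*$, the map $\phi$ preserves $\dist$ and $D^*$. But it takes a tuple within $\e$ of $D^*$ to a tuple at distance at least $\e'$ from $D^*$, a contradiction.
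\end{proof}

\begin{proof}[Proof of Theorem \ref{int}]
Let $\Pi'$ be the set of $x\in\Pi$ with $\dist(\pi x,c(\Z_1))<1/3$. For $x\in\Pi'$, let $m(x)\in\Z_1$ be the unique element with $\dist(\pi x,c(m(x)))<1/3$. By Lemma \ref{sep} with $\e=1/3$ and $\e'=2/3$, the relations
$$m(x)\le m(y),\qquad m(x)+m(y)=m(z),\qquad m(x)m(y)=m(z)$$
are internal on every internal subset of $\Pi'$.

Let $0<M\in\Z_1$ and $0<\e<1/3$. Apply Lemma \ref{sep} to $c(\Z_1)$ and a large ball of $\Pi$, and then cut the resulting set using the order. We get an internal set $I$ such that
\begin{equation}\label{I}
m(I)=[-M,M],\qquad \dist(\pi x,c(m(x)))<\e/2\ \text{ for all }x\in I .
\end{equation}
The quotient of $I$ by the relation $m(x)=m(y)$ is an $\omega'$-ultraproduct of {\it finite} linearly ordered sets, since balls in $\Theta$ are finite. Number their elements consecutively, giving the class $m=0$ the number $0$. We get an order isomorphism $\iota$ from $[-M,M]$ onto an interval of $\Z^{\omega'}$ such that $\iota\circ m$ is internal on $I$. By induction, these maps are compatible for different $I$ and $M$. They define an order embedding $\iota\colon\Z_1\to\Z^{\omega'}$ with convex image. It commutes with adding $1$, and the operations transported by $\iota$ are internal on intervals. By induction again, $\iota$ is a ring homomorphism.

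Put $\hat d_n=\log\iota(\eta)_n$. The powers of $\eta$ are cofinal in $\Z_1$, so $\iota(\Z_1)$ is the ring of moderate integers for $(\omega',\hat d)$. As in the discussion of $\sigma_*$, the map $\gamma o\mapsto\iota(\gamma)o$ is an isometry from $Y$ onto the space associated with $(\omega',\hat d)$. We replace $(\omega,d)$ by $(\omega',\hat d)$ using this isometry. Then $\iota$ is the identity, and $m$ is internal on every set $I$ as in (\ref{I}). Taking $M=\eta$, we see that a ball of radius $O(d_n')$ in $\Theta$ has at least $e^{d_n}$ elements. Hence $d_n=O(d_n')$.

Finally, let $(g,\gamma)$ range over an internal subset of $\Pi\times\Gamma_1$. Choose $M$ bounding the entries $\gamma_{ij}$, a set $I$ as in (\ref{I}), and an internal section $\zeta$ of $m|_I$. Let $D$ be the arithmetic set of all tuples $((c(\gamma_{ij})),\gamma o)$, and consider $x=((\zeta(\gamma_{ij})),g)$. If $\pi(g)=\gamma o$, then $\dist(\pi x,D)\le\e/2$. If $\dist(\pi x,D)<\e$, then $\dist(\pi(g),\gamma o)<\e$. One more application of Lemma \ref{sep} finishes the proof.
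\end{proof}

\section{Recovering the group}

We first explain why CH may be assumed in the proof of Theorem \ref{main}. Forcing with the countable partial functions from $\aleph_1$ to $\R$ makes CH true and adds no new countable sequences of old elements \cite[Chapter VII]{Ku}. So in the extension $\omega$ and $\omega'$ are still ultrafilters, and the two cones are the same metric spaces as before. They are still homeomorphic. The conclusion of the theorem is witnessed by a map between countable groups, and such a map must already exist in the ground model.

We therefore assume CH and the conclusion of Theorem \ref{int}.

\begin{lem}\label{rho}
The action of $\Pi$ on $Y$ is given by a homomorphism $\rho\colon\Pi\to\AU(\RR)$ which is internal on every internal subset of $\Pi$.
\end{lem}

\begin{proof}
Let $g\in\Pi$, $\gamma\in\Gamma_1$, and let $a\in\AU(\Q^\omega)$ be moderate. The equation
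\begin{equation}\label{ni}
g\cdot(\gamma o)=ao
\end{equation}
holds if and only if there are $h\in\Pi$ and $\gamma'\in\Gamma_1$ with $\pi(h)=\gamma o$, $\pi(gh)=\gamma'o$ and $\gamma'o=ao$. These three equations are nearly internal. When $(g,\gamma,a)$ ranges over an internal set, $h$ and $\gamma'$ can be confined to internal balls. Since $\Pi$ preserves $\dist$, it follows that (\ref{ni}) is nearly internal.

By Theorem \ref{homeo}, an element $g\in\Pi$ acts as $a\sigma_*$ with $a\in\AU(\RR)$, and $\ell(\sigma\eta)=1$ by Lemma \ref{unif}. The points $g\cdot(u_1(m\eta)o)$ and $au_1(m'\sigma(\eta))o$ coincide if $m'=\sigma(m)$, and are at distance at least $1$ otherwise. Hence $\sigma$ is internal on every interval of $\Z_1$. By induction it is the identity. So $g$ acts as an element $\rho(g)\in\AU(\RR)$. This element is unique by Lemma \ref{disc}(a), so $\rho$ is a homomorphism.

Let $g$ range over an internal set. For a suitable $C$, all $\rho(g)$ lie in the internal set of $a\in\AU(\Q^\omega)$ with norm at most $e^{Cd_n}$ and denominator at most $e^{d_n/4}$. By Lemma \ref{disc}(a), $\rho(g)$ is the only $a$ in this set such that $\dist(g\cdot(\gamma o),a\gamma o)<1/4$ for $\gamma=1,u_1(\eta),\dots,u_N(\eta)$. Since (\ref{ni}) is nearly internal, the graph of $\rho$ is internal.
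\end{proof}

Thus on each ball $\{|g_n|\le Cd_n'\}$ we have $\rho=(\rho_n)$, where $\rho_n$ takes values in $\AU(\Q)$ and respects products within the ball $\omega$-almost surely. Let $\Xi_n\le\AU(\Q)$ be the group generated by $\rho_n(S)$. Then $\rho(\Pi)\subset\prod^\omega\Xi_n$.

\begin{lem}\label{den}
There is a positive $q=(q_n)\in\Z_0$ such that, $\omega$-almost surely, $q_n$ is a common denominator for all elements of $\Xi_n$.
\end{lem}

\begin{proof}
Let $g\in\Theta$, $|g|\le2N$, and $m_n=\lfloor d_n'/2N\rfloor$. Suppose that $\omega$-almost surely some eigenvalue of $\rho_n(g)$ is not an algebraic integer. Its $p$-adic valuation is at most $-1/N$ for some prime $p$. So the denominator of $\rho_n(g^{m_n})=\rho_n(g)^{m_n}$ is at least $2^{m_n/N}$. Since $d_n=O(d_n')$, this contradicts $\rho(\Pi)\subset\AU(\RR)$. Hence the characteristic polynomial of $\rho_n(g)$ is integral.

By Shirshov's height theorem \cite{Sh} and the Amitsur--Levitzki identity, a ring generated by $|S|$ rational $N\times N$ matrices is spanned over $\Z$ by the products of at most $h$ powers of words of length at most $2N$ in the generators. Here $h$ depends only on $N$ and $|S|$. In our case the exponents can be taken less than $N$, by the Cayley--Hamilton theorem. So $\Xi_n$ lies in the $\Z$-span of the image under $\rho_n$ of a fixed finite subset of $\Theta$. Let $q_n$ be the least common denominator of this image.
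\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The kernel $K$ of $\rho$ fixes $o$, so it lies in the ball $\{|g_n|\le d_n'\}$ and is internal. Thus $K=\prod^\omega K_n$, where $\omega$-almost surely $K_n$ is a finite normal subgroup of $\Theta$. By Lemma \ref{unif} there is $C_1$ such that $\dist(x,y)\le2$ implies $\delta(x,y)<C_1$ for $x,y\in Y$.

Let $\Omega$ be the set of moderate elements of $\prod^\omega\Xi_n\Gamma$. By Lemma \ref{den}, $\Omega\subset\AU(\RR)$. The group $\Pi/K$ acts freely on $\Omega$ on the left via $\rho$, and $\Gamma_1$ acts on the right. The sets
$$\Omega_n=\{f\in\Xi_n\Gamma\mid\dist_X(o,fo)\le d_n\}$$
are finite. Their ultraproduct meets every $\Pi$-orbit in $\Omega$, because $\Pi$ is transitive on $Y$. If $\rho(g)$ takes one of its elements to another, then $|g_n|<C_1d_n'$. So the orbit relation on $\prod^\omega\Omega_n$ is internal, and it has an internal transversal $\mathcal T=\prod^\omega\mathcal T_n$ containing $1$. For $f\in\mathcal T$ and $\gamma\in\Gamma_1$ write
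$$f\gamma=\rho(\alpha(f,\gamma))\,(f*\gamma),\qquad \alpha(f,\gamma)\in\Pi/K,\quad f*\gamma\in\mathcal T .$$
Then $*$ is a right action of $\Gamma_1$ on $\mathcal T$, and $\alpha$ is a cocycle:
\begin{equation}\label{coc}
\alpha(f,\gamma\gamma')=\alpha(f,\gamma)\,\alpha(f*\gamma,\gamma').
\end{equation}

Let $f\in\mathcal T$ and $g\in\Pi$ with $|g_n|\le(C_1+1)d_n'$. Since $f$ preserves $Y$, there is $\gamma\in\Gamma_1$ with $f\gamma o=\pi(g)$. The word length of $\gamma_n$ is at most $C_2d_n$, where $C_2$ does not depend on $f$ and $g$. The points $\pi(g)$ and $\rho(\alpha(f,\gamma))o$ are at distance $\dist((f*\gamma)o,o)\le1$. Hence their $\delta$-distance is less than $C_1$.

For $f\in\mathcal T$ and $|\gamma_n|\le C_2d_n$, the elements $\alpha(f,\gamma)$ stay in a ball of $\Pi/K$. So $*$ and $\alpha$ are internal on this set, by Lemma \ref{rho}. The group $\Gamma$ is finitely presented. Hence for $\omega$-almost all $n$, the $n$-th components of $*$ and $\alpha$ extend from the ball of radius $C_2d_n$ to an action of $\Gamma$ on the finite set $\mathcal T_n$ and a cocycle $\alpha_n\colon\mathcal T_n\times\Gamma\to\Theta/K_n$. By \L o\'s' theorem and the previous paragraph, we can fix one such $n$, with $d_n'\ge1$, for which the following holds.
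\begin{enumerate}
\item[($**$)] For every $f\in\mathcal T_n$, every element of $\Theta/K_n$ of length at most $C_1d_n'+1$ is within $C_1d_n'$ of $\alpha_n(f,\Gamma)$.
\end{enumerate}
By ($**$) and (\ref{coc}), every element within $C_1d_n'+1$ of $\alpha_n(1,\Gamma)$ is within $C_1d_n'$ of it. Since the Cayley graph is connected, the $C_1d_n'$-neighborhood of $\alpha_n(1,\Gamma)$ is all of $\Theta/K_n$.

Let $\Gamma_0\le\Gamma$ be the stabilizer of $1\in\mathcal T_n$. It has finite index, and $j=\alpha_n(1,\cdot)\colon\Gamma_0\to\Theta/K_n$ is a homomorphism. The set $\alpha_n(1,\Gamma)$ is a finite union of right cosets of $j(\Gamma_0)$, so $j(\Gamma_0)$ has finite index in $\Theta/K_n$. The group $\Theta$ is infinite, so the kernel of $j$ has infinite index in $\Gamma_0$. By the normal subgroup theorem it is trivial. Thus $\Theta/K_n$ is commensurable with $\Gamma$.
\end{proof}

\end{document}
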